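\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\Mod{{\mathrm{Mod}}}
\def\St{{\mathrm{St}}}
\def\vcd{\operatorname{vcd}}
\def\ind{\operatorname{ind}}
\def\ga{\Gamma}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\M{\mathcal M}

\title{Minimal equivariant deformation retracts of Teichm\"uller spaces and spines of moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $g\geq 3$ we construct a $\Mod_g$-equivariant deformation retract of the Teichm\"uller space $\T_g$ which is the union of the translates of a single closed cell of dimension $4g-5$. For every $g\geq 2$ we obtain a spine which contains no smaller spine, and in which the fixed set of every finite subgroup has the least possible dimension. We then show that the coarse moduli space $\M_g$ deformation retracts onto a finite complex of dimension at most $4g-6$. This bound is sharp for $g=3,5$ and all $g\geq 7$.
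\end{abstract}

\section{Introduction}

Fix a closed oriented surface $S_g$ of genus $g\geq 2$. Its mapping class group $\Mod_g$ acts properly on the Teichm\"uller space $\T_g\cong\R^{6g-6}$. The quotient, regarded as a topological space, is the moduli space $\M_g$. An equivariant deformation retract of $\T_g$ is called a spine. Harer \cite{ha} showed that the virtual cohomological dimension $\vcd\Mod_g$ equals $4g-5$, so no spine has smaller dimension. Question 1.1 of \cite{bv} asks whether this bound is attained.

The model for this problem is the space of lattices in $\R^n$. There the well-rounded lattices form a spine of dimension $\vcd \mathrm{SL}(n,\Z)$ \cite{as}. Pettet and Souto \cite{ps} proved that this spine is also minimal under inclusion. For $n=2$ it is made of the translates of one edge, and for $n=3$ of the translates of one three-dimensional cell \cite{so}. For punctured surfaces, arc systems provide spines \cite{ha}, but they have no counterpart on a closed surface.

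For closed surfaces, Thurston \cite{th} proposed the set of surfaces filled by their systoles. Ji \cite{ji} pointed out difficulties with Thurston's argument. The main results of \cite{ji} are spines, defined by systoles, of codimension at least $1$ and at least $2$. Fortier Bourque \cite{fb} later showed that Thurston's set can have dimension greater than $4g-5$. Aramayona and Mart\'inez-P\'erez \cite{am} found a cocompact model of $\underline E\Mod_g$ of dimension $4g-5$, which is not given as a subset of $\T_g$.

The closest earlier work is in two preprints of Irmer \cite{ir1,ir2}. They assert that there is a spine of dimension $4g-5$ inside Thurston's set. Minimality under inclusion is discussed in \cite{ir2} and left open. We claim no priority for the number $4g-5$, and we use neither these preprints nor Thurston's retraction.

In this paper we construct a spine $Y$ of $\T_g$, with finitely many orbits of cells, which has the following properties (Theorem \ref{main}).
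\begin{enumerate}
\item For $g\geq3$, it is the union of the translates of {\em one} closed cell of dimension $4g-5$.
\item It is {\em minimal}: no proper closed subset of $Y$ which is stable under a finite index subgroup of $\Mod_g$ is contractible.
\item For {\em every} finite subgroup $F$, with normalizer $N(F)$, the fixed set $Y^F$ has the least possible dimension $\vcd N(F)$.
\item The complement $\T_g-Y$ is equivariantly a product with $\R$.
\end{enumerate}
In the quotient one can go below Harer's bound. We prove that {\em $\M_g$ deformation retracts onto a finite complex of dimension at most $4g-6$} (Theorem \ref{coarse}). By a theorem of Chan, Galatius and Payne \cite{cgp}, this is the exact minimum for $g=3,5$ and $g\geq7$.

The spine is the union of the descending manifolds of an invariant Morse function, which we build one isotropy stratum at a time. On the strata with affine closure we use plurisubharmonic functions. On the others we use Harer's theorem on the curve complex and the handle trading of Smale and Wall \cite{wa}. Three types of strata can have extra symmetry along a divisor. For these we follow Looijenga's well-known idea of bounding the topology of moduli spaces by covering them with few affine sets. The single top cell comes from Broaddus's theorem that the Steinberg module is cyclic \cite{br}. The drop to $4g-6$ comes from the vanishing of its coinvariants, proved by Church, Farb and Putman \cite{cfp}.

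Unlike the sets in \cite{ji}, our spine depends on choices, and we do not have an intrinsic description of it. Two other questions remain open: whether one orbit of top cells suffices for $g=2$, and whether $4g-6$ is sharp for $g=4,6$.

\section{Definition of spines and fixed point sets}

Write $\ga=\Mod_g$ and $\T=\T_g$. A {\em spine} is a $\ga$-stable subset onto which $\T$ has an equivariant strong deformation retraction. It is {\em cofinite} if it is a $\ga$-CW complex with finitely many orbits of cells.

Let $\ga_0$ be the level $3$ subgroup, which is normal and torsion-free. Then $M=\ga_0\backslash\T$ is a smooth quasi-projective variety on which the finite group $Q=\ga/\ga_0$ acts algebraically. We identify $\ga$-invariant objects on $\T$ with $Q$-invariant objects on $M$. An invariant function is an {\em exhaustion} if it is proper and bounded below on the quotient.

We recall the standard description of fixed sets \cite{ke,mh,gh}. A finite subgroup $F\subset\ga$ acts on $S_g$. We say that $F$ has {\em type} $(h,n)$ if $S_g/F$ has genus $h$ and $n$ cone points. Then $\T^F$ is a closed complex submanifold isomorphic to $\T_{h,n}$. The normalizer $N(F)$ acts on it, with finite kernel, through a finite index subgroup of $\Mod_{h,n}$. Here $\Mod_{h,n}$ may permute the marked points. The image $Z_F$ of $\T^F$ in $M$ is a smooth closed subvariety, and there are finitely many such subvarieties. Passing to the quotient curve gives a finite morphism from $Z_F$ to the coarse moduli space $\M_{h,n}$ of curves with $n$ unordered points. Put
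$$d(F)=3h-3+n,\qquad
e(F)=\begin{cases}0,&h=0,\\ h-1,&h\geq1,\ n\geq1,\\ h-2,&n=0,\end{cases}$$
$$v(F)=d(F)+e(F),\qquad k(F)=d(F)-e(F).$$

Harer \cite{ha} proved that $\vcd N(F)=v(F)$, and that for $d(F)>0$ the curve complex of type $(h,n)$ is homotopy equivalent to a wedge of spheres of dimension $k(F)-1$. Its reduced homology in that degree is the nonzero Steinberg module $\St(F)$. For small $\varepsilon$, the $\varepsilon$-thin part of $\T_{h,n}$ is homotopy equivalent to the curve complex, compatibly with the group action and with decreasing $\varepsilon$ \cite{ha,iv}. For $\St_g=\St(\{1\})$ we need two further results.

\begin{prop}\label{st}
The $\Z\ga$-module $\St_g$ is cyclic {\rm\cite[Theorem 4.2]{br}}. Its integral coinvariants $(\St_g)_\ga$ vanish {\rm\cite[\S3]{cfp}}.
\end{prop}

Call the types $(2,1)$, $(2,2)$ and $(3,0)$ {\em exceptional}. They all have $e=1$.

\begin{lem}\label{numbers}
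Let $F\subsetneq K$ be finite subgroups of $\ga$.
\begin{enumerate}
\item We have $e(K)\leq e(F)$, and hence $v(F)-v(K)\geq d(F)-d(K)\geq0$.
\item If $e(F)>0$ and $d(F)-d(K)\leq1$, then $[K:F]=2$ and $F$ has exceptional type.
\item If $g\geq3$, then $v(K)\leq 4g-7$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(h,n)$ and $(h',n')$ be the types of $F$ and $K$. The map $S_g/F\to S_g/K$ is a branched cover of degree $r=[K:F]$, not necessarily Galois. So $h'\leq h$, with strict inequality if $h\geq2$. Since $e(K)\leq\max(h'-1,0)$, this gives (1).

For a point $y$ of $S_g/F$ above a cone point of $S_g/K$, let $r_y$ be the local degree. Put $\epsilon_y=1$ if $y$ is a cone point, and $\epsilon_y=0$ otherwise. The Riemann--Hurwitz formula gives
$$d(F)=r(3h'-3)+\sum_y\Big(\tfrac32(r_y-1)+\epsilon_y\Big).$$
If $r_y=1$ then $\epsilon_y=1$. Hence each summand is at least $\frac34r_y$, strictly so when $\epsilon_y=1$. As $\sum r_y=rn'$, the hypothesis of (2) yields
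$$d(F)\geq\tfrac{3r}4\big(d(K)+h'-1\big)\geq\tfrac{3r}4\big(d(F)-2\big),$$
and the first inequality is strict if $n>0$. Now $e(F)>0$ implies $d(F)\geq4$. This forces $r=2$ and $d(F)\leq6$, with $d(F)\leq5$ if $n>0$. Only the exceptional types remain.

For $g\geq4$, part (3) follows from (1) and (2) applied to $\{1\}\subset K$. For $g=3$, either $h'\leq1$ or $K$ has type $(2,0)$. So $v(K)=d(K)$, which is at most $5$ because $\ga$ acts faithfully on $\T$.
\end{proof}

Suppose that the Levi form of a function on a complex $d$-manifold is positive definite on a complex subspace of codimension $q$ at a critical point. Then the index of that point is at most $d+q$. Indeed, if the Hessian is negative definite on a real subspace $V$, then the Levi form is negative definite on $V\cap iV$, so $2\dim V-2d\leq2q$. We also use that, for finite group actions, invariant Morse functions are dense among invariant functions in the fine $C^2$ topology and have equivariant Morse charts \cite{was}.

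\begin{lem}\label{levi}
If $e(F)=0$, then $Z_F$ is affine. If $F$ has exceptional type, then $\T^F$ has an $N(F)$-invariant Morse exhaustion with all indices at most $v(F)$.
\end{lem}
\begin{proof}
The first statement holds because $\M_{0,n}$, $\M_{1,n}$ and $\M_2$ are affine.

In each exceptional case, $\M_{h,n}$ contains a closed affine subvariety $D$ with affine complement. For $(3,0)$, take the hyperelliptic locus. It is a finite image of $\M_{0,8}$, and its complement is the moduli space of smooth plane quartics. For $(2,1)$, take the locus where the marked point is a Weierstrass point. For $(2,2)$, take the locus where the hyperelliptic involution exchanges the two points.

To check the last two cases, pass to a finite cover of the affine variety $\M_2$ carrying a universal curve. The complement of $D$ is obtained from this curve, or from its fibre square, by removing a relatively ample divisor. That divisor is the Weierstrass divisor in the first case, and the diagonal together with the graph of the involution in the second. So both complements are affine. Finally, $D$ is finite over $\M_2$ for $(2,1)$, and for $(2,2)$ it is a finite image of the complement just considered for $(2,1)$.

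Let $U_1\subset Z_F$ be the preimage of the complement of $D$. By Siu's theorem \cite{si}, a Stein subvariety has a Stein open neighborhood. Let $U_2$ be such a neighborhood of the preimage of $D$. Intersecting its finitely many $N(F)$-translates, we may assume it is invariant. By averaging, choose invariant strictly plurisubharmonic exhaustions $\phi_i$ of $U_i$.

Let $\rho$ be a smooth even function with $|\rho'|\leq\frac12$ and $\rho(t)=|t|/2$ for $|t|\geq1$. Put
$$\psi=\tfrac12(\phi_1+\phi_2)-\rho(\phi_1-\phi_2)\quad\text{on }U_1\cap U_2,$$
and $\psi=\phi_i$ where only $\phi_i$ is defined. This smoothing of $\min(\phi_1,\phi_2)$ is a smooth exhaustion of $Z_F$. On the kernel of $\partial(\phi_1-\phi_2)$, its Levi form is a convex combination of those of $\phi_1$ and $\phi_2$. So at every point the Levi form is positive definite on a complex hyperplane. A close invariant Morse approximation has indices at most $d(F)+1=v(F)$.
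\end{proof}

\section{Invariant Morse functions on the Teichm\"uller space}

For an isotropy group $F$, let $\T_F=\{x\in\T\mid\ga_x=F\}$. This is the complement in $\T^F$ of a locally finite union of proper complex submanifolds, so it is connected. The quotient $\Sigma_F=N(F)\backslash\T_F$ is a manifold. The sets $\ga\T_F$ are the {\em strata} of $\T$. For a finite group action, a stratum similarly means the orbit of a component of the set of points with a given isotropy group.

At a nondegenerate critical point $x$ of an invariant function, the tangent space splits $\ga_x$-invariantly into a negative space $V_x^-$ and a positive space $V_x^+$. Following \cite{bl}, we call $x$ {\em stable} if $\ga_x$ acts trivially on $V_x^-$. A {\em stable Morse function} on $\T$ is an invariant exhaustion with finitely many orbits of critical points, all of them stable.

We use complete invariant gradient-like vector fields which are standard in equivariant Morse charts. We write $D(x)$ and $A(x)$ for the descending and ascending manifolds of $x$. The flow preserves isotropy groups, and
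\begin{equation}\label{inside}
D(x)\subset\T_{\ga_x}\quad\text{if $x$ is stable.}
\end{equation}
Indeed, $\ga_x$ fixes $D(x)$ pointwise, and any element fixing a point of $D(x)$ fixes $x$.

The next lemma is essentially in \cite{may,bl}. We include the proof because we need to control the indices.

\begin{lem}\label{local}
Let a finite group act on a manifold with finitely many strata, and let $f$ be an invariant smooth function with compact critical set.
\begin{enumerate}
\item Let $B$ be a closed union of strata in which all critical points are stable. Let $\Sigma$ be another stratum such that $B\cup\Sigma$ is closed. Let $f'$ be an invariant Morse function on $\Sigma$ which equals $f$ outside a compact set. Then $f$ can be changed invariantly, on a compact set disjoint from $B$, so that $f|_\Sigma=f'$ and all critical points are stable. Such an $f'$ always exists.
\item A nondegenerate critical point $x$ can be replaced, by an invariant change near its orbit, with stable critical points. Up to the action, each of these has an isotropy group $K$ fixing $x$ and has index at most $\dim(V_x^-)^K$.
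\end{enumerate}
\end{lem}
\begin{proof}
By invariance, a point of $\Sigma$ is critical for $f$ exactly when it is critical for $f|_\Sigma$. The critical points in $B$ are isolated, so those in $\Sigma$ form a compact set. The quotient of $\Sigma$ is a manifold, so $f'$ exists.

Extend $f'-f$ invariantly with compact support off $B$, and add it to $f$. Then add a large multiple of $\mathrm{dist}(\cdot,\Sigma)^2$, cut off to small invariant neighborhoods of the critical points of $f'$. This leaves the function on $\Sigma$ unchanged and makes those points stable. Repeating the step on the remaining strata, larger isotropy groups first, proves (1).

For (2), write $f=f(x)-|u|^2+|w|^2$ with $u\in V_x^-$ and $w\in V_x^+$. By (1), there is an invariant compactly supported function $\kappa$ on $V_x^-$ such that $-|u|^2+\kappa(u)$ has only stable critical points. Add $\varepsilon^2\kappa(u/\varepsilon)\chi(|w|^2)$ to $f$, where $\chi$ is a cutoff function equal to $1$ near $0$. For small $\varepsilon$ the derivative with respect to $|w|^2$ stays positive. So the new critical points have $w=0$, and their Hessians are positive on $V^+_x$. This gives (2).
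\end{proof}

\begin{prop}\label{start}
There is a stable Morse function on $\T$ such that $\ind x\leq v(\ga_x)$ for every critical point $x$ with $e(\ga_x)=0$.
\end{prop}
\begin{proof}
Let $Z\subset M$ be the union of the $Z_F$ with $e(F)=0$. It is $Q$-stable, and it is affine since its components are. Choose regular functions $h_1,\dots,h_r$ which embed $Z$ as a closed subvariety of $\C^r$.

We may regard $M$ as a closed real algebraic subset of a Euclidean space. The real and imaginary parts of the $h_i$ then extend to real regular functions on $M$ \cite[\S\S3.2, 3.4]{bcr}. Put $\phi=\sum|h_i|^2$. As $\phi|_Z$ is proper and semialgebraic, we have $|x|^2\leq C(1+\phi(x))^p$ on $Z$ for some positive integers $C$ and $p$. The function
$$\phi(x)+\max\big(0,\ |x|^2-C(1+\phi(x))^p\big)^3$$
is a semialgebraic $C^2$ exhaustion of $M$ which equals $\phi$ on $Z$.

Its average over $Q$ is strictly plurisubharmonic on each $Z_F\subset Z$. Being semialgebraic, the average has finitely many critical values, so its critical set is compact. Both properties persist for a close invariant smooth Morse approximation. For that function, $\dim(V_x^-)^K\leq d(K)=v(K)$ whenever $K$ fixes a critical point $x$ and $e(K)=0$. Now apply Lemma \ref{local}(2) to each critical orbit.
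\end{proof}

To treat the other strata we need a general position argument.

\begin{lem}\label{push}
Let $\psi$ be an invariant Morse exhaustion of an $m$-manifold with a proper action of a discrete group. Let $c$ be a regular value, and let $P$ be an open set preserved by the flow. Suppose that the descending manifolds of the critical points below $c$ either miss $P$ or have dimension at most $s$. Then $(P,P\cap\{\psi\geq c\})$ is $(m-s-1)$-connected.
\end{lem}
\begin{proof}
A disk in $P$ of dimension at most $m-s-1$, with boundary above $c$, can be perturbed to miss these descending manifolds. The ascending flow then carries the whole disk above $c$ in finite time.
\end{proof}

Let $f$ be a stable Morse function, and write $P_{\geq c}=P\cap\{f\geq c\}$, and similarly $P_{\leq c}$. We say that $f$ is {\em prepared} at an isotropy group $F$ if there are regular values $a<b$ with two properties:
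\begin{itemize}
\item every critical point $x\in\T^F-\T_F$ lies below $a$ and has $\ind x\leq v(\ga_x)$;
\item every critical point in $\T_F$ lies between $a$ and $b$.
\end{itemize}
Assume this, and abbreviate $X=\T^F$, $\Sigma=\Sigma_F$, $k=k(F)$ and $v=v(F)$. Thus $\dim_\R X=k+v$.

The sets $X_{\geq c}$ with $c\geq b$ are homotopy equivalent under inclusion, and so are the thin parts of $X\cong\T_{h,n}$. Each member of either family contains a member of the other, by Mumford's compactness criterion. Hence $X_{\geq b}$ is homotopy equivalent to the curve complex. Since $X$ is contractible, for $k\geq3$ we obtain
\begin{equation}\label{end}
(X,X_{\geq b})\ \text{is $(k-1)$-connected},\qquad H_k(X,X_{\geq b})\cong\St(F),
\end{equation}
and the isomorphism is $N(F)$-equivariant.

We next cut a compact cobordism out of $\Sigma$. The level $\{f=b\}$ of $\Sigma$ is the interior of a compact manifold with boundary. One sees this by removing tubular neighborhoods of the deeper strata from the closed $Q$-manifold $\{f=b\}\subset M$. The points of this level of $\Sigma$ which do not flow down to level $a$ form a compact set, because all points of $X-\T_F$ at level $b$ do flow down to $a$.

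Let $V$ be the complement in this level of an open collar at infinity, with that compact set in its interior. Let $W$ be what remains of $\Sigma\cap f^{-1}[a,b]$ after deleting the trajectories through the collar. Then $W$ is a compact cobordism with upper end $V$. It is a product along its side $\partial V\times[a,b]$, and it contains all critical points in $\Sigma$. By \eqref{inside}, every point of $\Sigma$ below $a$ flows up to level $a$. Therefore
\begin{equation}\label{cob}
(W,V)\hookrightarrow(\Sigma,\Sigma_{\geq b})\quad\text{is a homotopy equivalence of pairs.}
\end{equation}
Write $\Lambda=\Z[\pi_1\Sigma]$.

\begin{lem}\label{conn}
Let $f$ be prepared at $F$.
\begin{enumerate}
\item Suppose that $k\geq3$ and that $X-\T_F$ has complex codimension at least $2$ in $X$. Then $(W,V)$ is $(k-1)$-connected, $\pi_1W=N(F)/F$, and $H_k(W,V;\Lambda)\cong\St(F)$.
\item If $e(F)>0$, then $(W,V)$ is $(k-1)$-connected.
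\end{enumerate}
\end{lem}
\begin{proof}
In case (1) put $P=X$. In case (2) we have $k\geq3$, so by (1) and Lemma \ref{numbers}(2) we may assume that $F$ has exceptional type. We then put
$$P=\{x\in X\mid\ga_x\cap N(F)=F\}.$$
If $x\in P-\T_F$ in this case, then $F$ is not normal in $\ga_x$, so $[\ga_x:F]\geq3$. Hence in both cases $R=P-\T_F$ has complex codimension at least $2$, by Lemma \ref{numbers}(2).

We claim that $(P,P_{\geq b})$ is $(k-1)$-connected. In case (1) this is \eqref{end}. In case (2), take the function $\psi$ of Lemma \ref{levi} and a regular value $c$ with $\{\psi\geq c\}\subset X_{\geq b}$. The flows of $f$ and of $\psi$ are $N(F)$-equivariant, so both preserve $P$. The ascending flow of $f$ moves the boundary of any disk in $(P,P_{\geq b})$ into $\{\psi\geq c\}$. Lemma \ref{push} for $\psi$, with $s=v$, now proves the claim.

By \eqref{inside}, a critical point of $f|_X$ below $a$ whose descending manifold meets $P$ lies in $R$. Its index is at most $v-2$, by Lemma \ref{numbers}(1). So $(P,P_{\geq a})$ is $(k+1)$-connected by Lemma \ref{push}, and
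$$\pi_j(P_{\geq a},P_{\geq b})\cong\pi_j(P,P_{\geq b})\qquad(j\leq k).$$
As $k\geq3$, the spaces $P_{\geq a}$ and $P_{\geq b}$ are connected and have the same fundamental group.

Now delete $R$ from both spaces. This preserves connectedness and fundamental groups, since $R$ has real codimension at least $4$. It also preserves the relative homology with any local coefficients. Indeed, outside the preimage of $W$ the region between levels $a$ and $b$ is a product along the flow. So by excision both relative groups are those of the preimage of $(W,V)$.

The relative Hurewicz theorem in the universal covers now shows that deleting $R$ preserves the relative homotopy groups through degree $k$. With \eqref{cob}, this proves the connectivity statements. In case (1), $\T_F$ is simply connected, and the remaining assertions follow from \eqref{end}.
\end{proof}

\begin{prop}\label{trade}
Let $W$ be a compact connected smooth cobordism of dimension $m$ which is a product along its side, and let $V$ be one end. Suppose that $(W,V)$ is $(k-1)$-connected, where $3\leq k\leq m-5$. Then $W$ has a handle decomposition on $V$ with all indices at least $k$. If $H_k(W,V;\Z[\pi_1W])$ is a cyclic module, there is such a decomposition with exactly one $k$-handle.
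\end{prop}
\begin{proof}
The first assertion is a case of Wall's theorem \cite[Theorem 3]{wa}: if $(W,V)$ is $r$-connected and $r\leq m-4$, the handles of index at most $r$ can be eliminated.

For the second, let $C_*$ be the resulting handle chain complex over $\Z[\pi_1W]$, with $k$-handles $x_1,\dots,x_s$. Their classes generate the cyclic module $C_k/\partial C_{k+1}$. Introduce a cancelling pair of indices $k$ and $k+1$. Slide the new $k$-handle $x_0$ over the others until its class is a generator. Then slide each $x_i$, $i\geq1$, over $x_0$ until its class is zero, that is, until $x_i\in\partial C_{k+1}$.

For each $i\geq1$, introduce a cancelling pair of indices $k+1$ and $k+2$. Slide the new $(k+1)$-handle $y_i$ over the old ones until $\partial y_i=x_i$. The level above the $k$-handles has fundamental group $\pi_1W$, and the relevant attaching and belt spheres in it have codimension at least $3$. So the Whitney trick applies, and $y_i$ cancels $x_i$.
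\end{proof}

For $g=3$ the hyperelliptic locus $H\subset\T$ is a divisor, so Lemma \ref{conn}(1) does not apply to the trivial group. The next lemma replaces it. Note that $H$ is smooth, since a curve has at most one hyperelliptic involution.

\begin{lem}\label{three}
Let $g=3$ and let $f$ be prepared at $F=\{1\}$. Suppose that $f|_H$ has exactly one orbit of critical points of index $5$, that these have isotropy of order $2$, and that they lie above the other critical points of $f|_H$. Then $H_5(W,V;\Lambda)$ is cyclic.
\end{lem}
\begin{proof}
Write $\Omega=\T_{\{1\}}$. The level $\{f=b\}$ is transverse to $H$. So there is a closed invariant tubular neighborhood $\pi\colon U\to H$ with $U_{\geq b}=\pi^{-1}(H_{\geq b})$, contained in a slightly larger one with the same property. Put $E=\Omega\cap(U\cup\T_{\geq b})$.

We first show that $(\Omega,E)$ is $5$-connected. The image of $\T-H$ in $M$ is affine, so $\T-H$ has an invariant Morse exhaustion $\psi$ with indices at most $6$. Choose a regular value $c$ such that $J=\{\psi\leq c\}$ contains the complement of $U\cup\T_{\geq b}$.

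The ascending flow of $f$ carries $\T_{\geq b}$ off $J$ in some time $t$. It preserves $H$, so some invariant neighborhood $U'$ of $H$ stays off $J$ up to time $t$. Shrink $U$ radially into $U'$ by an equivariant isotopy preserving $\T_{\geq b}$, and then apply the flow for time $t$. This moves $E$ within itself into $\{\psi>c\}$. Lemma \ref{push}, with $m=12$ and $s=6$, gives the asserted connectivity.

It follows that $H_5(\Sigma,\Sigma_{\geq b};\Lambda)$ is a quotient of $H_5(\ga\backslash E,\Sigma_{\geq b};\Lambda)$. By excision and radial projection, the latter is $H_5(C,C_{\geq b};\Lambda)$. Here $C=\ga\backslash(\Omega\cap\partial U)$ is an $11$-manifold, filtered by $f\circ\pi$.

Lift the flow of $f|_H$ to the circle bundle $\partial U$ by an invariant connection. Let $c'$ separate the index $5$ orbit from the other critical points of $f|_H$. Those have index at most $4$, so the preimages of their descending manifolds have dimension at most $5$. The proof of Lemma \ref{push} shows that $(C,C_{\geq c'})$ is $5$-connected. Hence our module is a quotient of $H_5(C_{\geq c'},C_{\geq b};\Lambda)$.

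Up to homotopy, $C_{\geq c'}$ is obtained from $C_{\geq b}$ by attaching one copy of $S^1\times D^5$ along $S^1\times S^4$. This copy is the circle bundle over the ascending disk, divided by the involution, which acts freely on each circle. So the last module is $H_0(S^1;\Lambda)$, a quotient of $\Lambda$.
\end{proof}

\begin{thm}\label{morse}
For every $g\geq2$ there is a stable Morse function on $\T_g$ such that $\ind x\leq v(\ga_x)$ at every critical point $x$. For $g\geq3$ it can be chosen with exactly one orbit of critical points of index $4g-5$.
\end{thm}
\begin{proof}
Start with the function of Proposition \ref{start}. For $g=2$ all finite subgroups have $e=0$, and we are done.

For $g\geq3$, list the conjugacy classes of isotropy groups with $e>0$. If $g=3$, add the group generated by a hyperelliptic involution. Order the list as $F_1,\dots,F_s=\{1\}$, with nonincreasing cardinalities. We treat these groups in turn.

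Let $F=F_j$, and let $B$ be the union of all strata other than those of $F_j,\dots,F_s$. By induction, the index bound holds on $B$. By Lemma \ref{numbers}(1), both $B$ and $B\cup\ga\T_F$ are closed, and $\T^F-\T_F\subset B$. By \eqref{inside}, a trajectory descending from a critical point in either of these closed sets ends in the same set.

The rearrangement theorem \cite[Theorem 4.1]{mi} exchanges adjacent critical levels which are not joined by a trajectory. Its proof becomes equivariant on averaging the auxiliary function. So we can place the critical points in $B$ lowest, keeping their order, then those in $\ga\T_F$, and then the rest. Now $f$ is prepared at $F$.

If $e(F)>0$, then $k(F)\geq3$ and $v(F)\geq5$. Lemma \ref{conn} and Proposition \ref{trade} give a handle decomposition of $W$ on its upper end with indices at least $k(F)$. Equivalently, they give a Morse function on $W$, equal to $f$ near $\partial W$, with indices at most $v(F)$ and with critical values ordered by index. Lemma \ref{local}(1) extends it to a stable Morse function on $\T$ which is unchanged near $B$.

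Suppose next that $g=3$ and $F$ is hyperelliptic. The type is $(0,8)$, so $k=v=5$. Any larger isotropy group centralizes $F$, and so induces a nontrivial rotation of the sphere with eight marked points. The quotient by this rotation has at most six marked or branch points. Hence $\T^F-\T_F$ has complex codimension at least $2$. The group $N(F)$ maps onto $\Mod_{0,8}$, over which $\St(F)$ is cyclic \cite{bbm}. By Lemma \ref{conn}(1) and Proposition \ref{trade}, the same construction now leaves exactly one orbit of index $5$ in $H$. So the hypotheses of Lemma \ref{three} hold at the next step.

At the last step $F=\{1\}$, and $H_{2g-1}(W,V;\Lambda)$ is cyclic. For $g\geq4$ this follows from Lemma \ref{numbers}(2), Lemma \ref{conn}(1) and Proposition \ref{st}. For $g=3$ it is Lemma \ref{three}. Proposition \ref{trade} therefore leaves one free orbit of index $4g-5$. By Lemma \ref{numbers}(3), this index occurs in no other stratum.
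\end{proof}

\section{Deformation of Teichm\"uller space to a minimal spine}

\begin{prop}\label{cw}
Let $f$ be a stable Morse function on $\T$. After a small invariant perturbation of the vector field, all descending and ascending manifolds are transverse. Then $Y=\bigcup_xD(x)$ is a cofinite spine with open cells $D(x)$. The closure of $D(x)$ contains $D(y)$ whenever a trajectory descends from $x$ to $y$. If $b$ exceeds all critical values, then $\T-Y$ is equivariantly diffeomorphic to $f^{-1}(b)\times\R$.
\end{prop}
\begin{proof}
The transversality is proved in \cite[\S7]{bl}; we recall the argument. Treat the critical orbits in order of increasing value, and let $F=\ga_x$. By \eqref{inside}, Smale's perturbation of the descending sphere of $x$ can be made in the manifold $\Sigma_F$ and extended equivariantly. This gives transversality inside $\T^F$.

If $z\in D(x)\cap A(y)$, then $F$ fixes $y$. The normal space of $A(y)$ at $z$ is isomorphic to $V_y^-$ as a representation of $F$, and so it is trivial. Thus the tangent space of $A(y)$ at $z$ contains the normal space of $\T^F$, and transversality holds in $\T$.

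Near the critical points the flow is the Euclidean gradient flow in Morse charts. Under these hypotheses, \cite[Theorems 3.4, 3.7 and 3.8]{qi} shows that the descending manifolds in $M$ are the open cells of a finite CW complex, with the stated closure relation. The stabilizer of each cell fixes it pointwise, so $Y$ is a cofinite $\ga$-CW complex.

A point lies in $Y$ exactly when its ascending trajectory never reaches level $b$. This gives the product structure on $\T-Y$. It also shows that $Y=\bigcap_{t\geq0}\varphi_t(\T_{\leq b})$, where $\varphi_t$ is the descending flow.

A finite $Q$-CW complex is an equivariant neighborhood retract \cite{ja}. So there is an equivariant retraction $r$ of an invariant neighborhood $U$ onto $Y$. Fix an invariant metric, and shrink $U$ so that $z$ and $r(z)$ are always joined by a unique short geodesic. By compactness in $M$, we have $\varphi_t(\T_{\leq b})\subset U$ for some $t$. First retract $\T$ onto $\varphi_t(\T_{\leq b})$ along trajectories, and then move each $z$ to $r(z)$ along the geodesic. Both homotopies are equivariant and fix $Y$ pointwise.
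\end{proof}

The inclusion $Y\subset\T_{\leq b}$ is an equivariant homotopy equivalence of cocompact spaces. So Lefschetz duality and \eqref{end} give isomorphisms of $\ga$-modules
\begin{equation}\label{dual}
H^{4g-5}_c(Y)\cong H_{2g-1}(\T,\T_{\geq b})\cong\St_g.
\end{equation}

\begin{thm}\label{main}
For every $g\geq2$ there is a cofinite spine $Y$ of $\T_g$ with the following properties.
\begin{enumerate}
\item $Y$ is the union of the closures of its cells of dimension $4g-5$. For $g\geq3$ these cells form a single $\Mod_g$-orbit.
\item No proper closed subset of $Y$ which is stable under a finite index subgroup of $\Mod_g$ is contractible.
\item $\dim Y^F=\vcd N(F)$ for every finite subgroup $F\subset\Mod_g$.
\item $\T_g-Y$ is equivariantly diffeomorphic to $L\times\R$, for a smooth invariant hypersurface $L$ with compact quotient.
\end{enumerate}
\end{thm}
\begin{proof}
Take $f$ from Theorem \ref{morse} and $Y$ from Proposition \ref{cw}. Then (4) holds. The fixed set $Y^F$ consists of the cells $D(x)$ with $F\subset\ga_x$. These have dimension at most $v(\ga_x)\leq v(F)$. Conversely, $Y^F$ is a deformation retract of $\T^F$. So it is a contractible complex with a proper action of $N(F)$, and $\dim Y^F\geq\vcd N(F)$. This proves (3). The changes made below preserve the indices and isotropy groups of the critical points, so (3) and (4) will persist.

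Put $v=4g-5$, and call the critical points of index $v$ {\em top points}. They lie in the open stratum $\Omega$. By transversality and rearrangement, we may put them on one level above all other critical points. Let $L'$ be a regular level just below them.

The image of $L'$ in $M$ is connected, since $M$ is connected and built from handles of codimension at least $2$. The other strata meet $L'$ in codimension at least $2$. So $P=\ga\backslash(\Omega\cap L')$ is a connected manifold. The same holds for a level above the top points.

For a top point $x$, let $\sigma_x\in H^v_c(Y)$ be the class of the cochain which is $1$ on $D(x)$ and $0$ on all other cells. These classes generate the nonzero group \eqref{dual}, and $\sigma_x$ corresponds to the ascending disk of $x$. We arrange that every $\sigma_x$ is nonzero. For $g\geq3$ this is automatic, since there is one orbit. For $g=2$, regard the ascending disks as the cores of $3$-handles in the $6$-manifold $\ga\backslash\Omega$. Slide each handle whose class is zero over one whose class is nonzero. From now on the vector field is changed only below the top points, so the ascending disks stay fixed.

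Let $y$ be any other critical point. Since $\ga_y$ acts trivially on $V_y^-$, the set $\Omega\cap A(y)$ is open and dense in $A(y)$. The points of $A(y)$ whose trajectories miss $L'$ lie in descending manifolds of critical points below $L'$. By transversality they have measure zero in $A(y)$. Hence $A(y)$ meets $\Omega\cap L'$, in a submanifold of codimension $\ind y\leq v-1$.

Choose one point of this intersection for each orbit of such critical points $y$. This gives finitely many distinct points of $P$. The descending sphere of a top point is an embedded $(v-1)$-sphere in the connected manifold $P$. A compactly supported isotopy makes it pass through each chosen point, transversally to the corresponding ascending manifold.

Realize this isotopy by changing the vector field just above $L'$ \cite[Lemma 4.7]{mi}, and perturb again as in Proposition \ref{cw}. The transverse intersections survive. Thus every $y$ is the end of a trajectory descending from a top point, and (1) follows.

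To prove (2), suppose that $Z\subsetneq Y$ is closed, contractible, and stable under a finite index subgroup $\ga'$. We may assume $\ga'\subset\ga_0$. By (1), $Z$ misses a point $z$ of some open top cell $D(x)$. The class
$$\sigma_x\in H_c^v(Y)=H^v(\ga'\backslash Y;\Z\ga')$$
restricts to zero on the complement of the image of $z$, and hence on $\ga'\backslash Z$. But $Z$ and $Y$ are both contractible, so $\ga'\backslash Z\to\ga'\backslash Y$ is a weak homotopy equivalence. It therefore induces an isomorphism on cohomology with local coefficients. This contradicts $\sigma_x\neq0$.
\end{proof}

\begin{rem}
Part (3) also gives, whenever $2h-2+n>0$, a spine of $\T_{h,n}$ of dimension $\vcd\Mod_{h,n}$ which is equivariant for the group permuting the punctures. Give all $n$ points cone order $4$. Take the cover defined by a characteristic torsion-free subgroup of finite index in the orbifold group, and let $F$ be its deck group. Every element of $\Mod_{h,n}$ lifts to $N(F)$, so $Y^F\subset\T^F\cong\T_{h,n}$ is such a spine.
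\end{rem}

\section{Deformation of the moduli space to a complex of dimension $4g-6$}

The spine of Theorem \ref{main} contains no smaller spine. Nevertheless, after a suitable choice of the vector field its quotient can be retracted further.

\begin{thm}\label{coarse}
For every $g\geq2$, the space $\M_g$ has a strong deformation retract which is a finite CW complex of dimension at most $4g-6$. For $g=3,5$ and $g\geq7$, no CW complex of dimension less than $4g-6$ is homotopy equivalent to $\M_g$.
\end{thm}
\begin{proof}
The second statement holds because $H^{4g-6}(\M_g;\Q)\neq0$ in these genera \cite[Theorem 1.1]{cgp}. The space $\M_2$ is the quotient of $\C^3$ by a linear action of $\Z/5$ \cite{ig}, so it retracts to a point.

Let $g\geq3$ and $v=4g-5$. Take $f$ and $Y$ from Theorem \ref{morse} and Proposition \ref{cw}. Then $\bar Y=\ga\backslash Y$ is a finite CW complex with one $v$-cell, and it is a strong deformation retract of $\M_g$.

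By Lemma \ref{numbers}(3), the cells of $Y$ of dimensions $v-1$ and $v$ have trivial stabilizers. In these degrees, summation over $\ga$ identifies the coinvariants of the compactly supported cellular cochains of $Y$ with the cellular cochains of $\bar Y$. Taking coinvariants is right exact, so \eqref{dual} and Proposition \ref{st} give
$$H^v(\bar Y;\Z)=H_c^v(Y)_\ga=(\St_g)_\ga=0.$$
In other words, the boundary $\beta$ of the $v$-cell is a primitive element of the free abelian group $C_{v-1}(\bar Y)$.

By transversality, we may rearrange $f$ so that its critical values depend only on the index and increase with it. Take regular values $c_0<c_1$ immediately below and above the points of index $v-1$. Then
$$C_{v-1}(\bar Y)=H_{v-1}\big((\M_g)_{\leq c_1},(\M_g)_{\leq c_0}\big).$$
The descending disks form the cellular basis of this group, and $\beta$ is the class of the descending sphere of the top point in level $c_1$.

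All critical points between $c_0$ and $c_1$ lie in the free stratum. As in \S3, they lie in a compact connected cobordism in the quotient of that stratum, outside which the region between the two levels is a product. Since $2\leq v-1\leq 6g-8$, the basis theorem \cite[Theorem 7.6]{mi} applies: handle slides in the interior of this cobordism make the descending disks represent any prescribed integral basis. Choose a basis containing $\beta$, and restore transversality by a small perturbation.

In the new complex $\bar Y$, the cellular boundary of the $v$-cell is a single $(v-1)$-cell. Delete these two open cells. What remains is a subcomplex $Y'$ of dimension at most $v-1$ with $H_*(\bar Y,Y';\Z)=0$.

The space $\M_g$ is simply connected \cite{mac}, and the deleted cells have dimension at least $6$. So $\bar Y$ and $Y'$ are both simply connected. By Whitehead's theorem, $Y'$ is a strong deformation retract of $\bar Y$, and hence of $\M_g$.
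\end{proof}

\begin{rem}
Theorem \ref{coarse} is consistent with Harer's bound because the last retraction does not lift to $\T_g$. Indeed, the preimage of $Y'$ is not contractible.

The count in Theorem \ref{main}(1) has no analogue one dimension lower. By \cite{cgp}, the dimension of $H^{4g-6}(\M_g;\Q)$ grows at least exponentially in $g$. So does the number of orbits of $(4g-6)$-cells in any cofinite spine.
\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{am} J. Aramayona, C. Mart\'inez-P\'erez, The proper geometric dimension of the mapping class group, Algebr. Geom. Topol. 14 (2014).
\bibitem{as} A. Ash, Small-dimensional classifying spaces for arithmetic subgroups of general linear groups, Duke Math. J. 51 (1984).
\bibitem{bl} E. Bao, T. Lawson, Morse homology and equivariance, arXiv:2409.04694.
\bibitem{bbm} J. Birman, N. Broaddus, W. Menasco, Finite rigid sets and homologically nontrivial spheres in the curve complex of a surface, J. Topol. Anal. 7 (2015).
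\bibitem{bcr} J. Bochnak, M. Coste, M.-F. Roy, {\em Real Algebraic Geometry}, Springer, 1998.
\bibitem{bv} M. Bridson, K. Vogtmann, Automorphism groups of free groups, surface groups and free abelian groups, Proc. Sympos. Pure Math. 74 (2006).
\bibitem{br} N. Broaddus, Homology of the curve complex and the Steinberg module of the mapping class group, Duke Math. J. 161 (2012).
\bibitem{cgp} M. Chan, S. Galatius, S. Payne, Tropical curves, graph complexes, and top weight cohomology of $\M_g$, J. Amer. Math. Soc. 34 (2021).
\bibitem{cfp} T. Church, B. Farb, A. Putman, The rational cohomology of the mapping class group vanishes in its virtual cohomological dimension, Int. Math. Res. Not. (2012).
\bibitem{fb} M. Fortier Bourque, The dimension of Thurston's spine, arXiv:2211.08923.
\bibitem{gh} G. Gonz\'alez-D\'iez, W. Harvey, Moduli of Riemann surfaces with symmetry, London Math. Soc. Lecture Note Ser. 173 (1992).
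\bibitem{ha} J. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, Invent. Math. 84 (1986).
\bibitem{ig} J. Igusa, Arithmetic variety of moduli for genus two, Ann. of Math. 72 (1960).
\bibitem{ir1} I. Irmer, An equivariant deformation retraction of the Thurston spine, arXiv:2211.03429.
\bibitem{ir2} I. Irmer, Understanding the well-rounded deformation retraction of Teichm\"uller space, arXiv:2509.06339.
\bibitem{iv} N. Ivanov, Mapping class groups, in {\em Handbook of Geometric Topology}, North-Holland, 2002.
\bibitem{ja} J. Jaworowski, Extensions of $G$-maps and Euclidean $G$-retracts, Math. Z. 146 (1976).
\bibitem{ji} L. Ji, Well-rounded equivariant deformation retracts of Teichm\"uller spaces, Enseign. Math. 60 (2014), 109--129.
\bibitem{ke} S. Kerckhoff, The Nielsen realization problem, Ann. of Math. 117 (1983).
\bibitem{mac} C. Maclachlan, Modulus space is simply-connected, Proc. Amer. Math. Soc. 29 (1971).
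\bibitem{mh} C. Maclachlan, W. Harvey, On mapping-class groups and Teichm\"uller spaces, Proc. London Math. Soc. 30 (1975).
\bibitem{may} K. H. Mayer, $G$-invariante Morsefunktionen, Manuscripta Math. 63 (1989).
\bibitem{mi} J. Milnor, {\em Lectures on the h-Cobordism Theorem}, Princeton Univ. Press, 1965.
\bibitem{ps} A. Pettet, J. Souto, Minimality of the well-rounded retract, Geom. Topol. 12 (2008).
\bibitem{qi} L. Qin, On moduli spaces and CW structures arising from Morse theory on Hilbert manifolds, J. Topol. Anal. 2 (2010); arXiv:1012.3643.
\bibitem{si} Y.-T. Siu, Every Stein subvariety admits a Stein neighborhood, Invent. Math. 38 (1976).
\bibitem{so} C. Soul\'e, The cohomology of $SL_3(\Z)$, Topology 17 (1978).
\bibitem{th} W. Thurston, A spine for Teichm\"uller space, preprint, 1985.
\bibitem{wa} C. T. C. Wall, Geometrical connectivity I, J. London Math. Soc. (2) 3 (1971).
\bibitem{was} A. Wasserman, Equivariant differential topology, Topology 8 (1969).
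\end{thebibliography}

\end{document}
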